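# Which varieties are mirror to simplicial skeleta?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katzarkov and Kerr used the skeleton $L_K\subset T^*\mathbb R^m$ of a simplicial complex to construct mirrors of quasi-affine toric varieties. We determine all schemes that acquire a mirror when orthants may be deleted from $L_K$. A separated scheme $X$ of finite type over $\mathbb Q$ has such a mirror if and only if its diagonal class decomposes in $G_0(X\times X)$. When it does not, no Weinstein sector is mirror to $X$. For a smooth quasi-projective variety with an action of $\mathbb G_m^r$ we prove an equivariant version in $T^*(\mathbb T^r\times\mathbb R^m)$, with $m$ linear in $\dim X$.

## 1. Introduction

Write $\operatorname{Coh}X$ for the bounded dg derived category of coherent sheaves.

### Previous results

Let $K$ be a simplicial complex on $\{1,\dots,m\}$, including the empty face. Put
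$$L_K=\bigcup_{\sigma\in K}\{z : z_j\in i\mathbb R_{\ge0}\ (j\in\sigma),\ z_j\in\mathbb R\ (j\notin\sigma)\}\subset\mathbb C^m=T^*\mathbb R^m .$$
Katzarkov and Kerr [KK] computed its partially wrapped Fukaya category. From periodic copies of $L_K$ they obtained equivariant and non-equivariant mirror symmetry for the open toric subvarieties of $\mathbb A^m$, with the skeleta of [FLTZ].

Kuwagaki's theorem [Ku], combined with Ganatra–Pardon–Shende [GPS1], extends this to all normal toric varieties and a large class of toric stacks. Mirrors are also known for further families, including toric boundary divisors [GS], log Calabi–Yau surfaces [HK] and truncated cluster varieties [GL]. Recently Hlavinka [Hl] treated "cluster models", which include the varieties of [KK], and reported related work of Hu and Shende on cluster varieties. These results start from toric or cluster data. I know of no earlier criterion deciding which varieties have a mirror.

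### New results

All categories are $\mathbb Z$-graded and $\mathbb Q$-linear. We use the partially wrapped Fukaya categories of [GPS1, GPS2].

A *skeleton* is a closed conic subanalytic isotropic subset $L\subset T^*N$. It need not contain the zero section. Its *support* is its image in $N$. Define
$$\mathcal W(L)=\operatorname{Perf}\big(\mathcal W(T^*N,\partial_\infty L)\,/\,\text{cotangent fibres disjoint from }L\big).$$

An *orthant skeleton* is obtained from some $L_K$ by deleting some of its open orthants $\prod_j\zeta_j\mathbb R_{>0}$, where $\zeta_j\in\{1,-1,i\}$. In this case $\mathcal W(L)$ is simply the category of $\mathbb C^m$ stopped at $L\cap S^{2m-1}$ (see §2.2).

**Theorem A.** Let $X$ be a separated scheme of finite type over $\mathbb Q$, with dualizing complex $\omega_X$. The following are equivalent.

1. $\operatorname{Coh}X\simeq\mathcal W(L)$ for some orthant skeleton $L$.
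2. The class $[\Delta_*\omega_X]$ lies in the image of $G_0(X)\otimes G_0(X)\to G_0(X\times X)$.

If (2) fails, then $\operatorname{Coh}X$ is not equivalent to $\operatorname{Perf}\mathcal W(Y)$ for any Weinstein sector $Y$.

No smoothness, normality, reducedness, properness or group action is assumed. For smooth $X$ one may replace $\Delta_*\omega_X$ by $\mathcal O_\Delta$.

**Theorem B.** Let $X$ be a smooth quasi-projective $\mathbb Q$-variety of dimension $d$ with an action of $T=\mathbb G_m^r$, $r\ge0$. Put $m=320d+162$. The following are equivalent.

1. There is a compactly supported polyhedral skeleton $L\subset T^*(\mathbb T^r\times\mathbb R^m)$ whose lift $\tilde L\subset T^*(\mathbb R^r\times\mathbb R^m)$ satisfies $\mathcal W(\tilde L)\simeq\operatorname{Coh}^TX$, with deck transformations acting as twists by characters.
2. The class $[\mathcal O_\Delta]$ lies in the image of $K_0^T(X)\otimes K_0^T(X)\to K_0^T(X\times X)$.

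In that case $\mathcal W(L)\simeq\operatorname{Coh}X$ as well. Given finitely many invariant open sets $U_i\subset X$, one can choose $L$ together with subskeleta $L_i\subset L$ so that passing from $L$ to $L_i$ is mirror to restriction to $U_i$.

For $r=0$ the bound is optimal up to a constant factor, since $m\ge d$ is necessary (§6).

**Theorem C.** An idempotent-complete pretriangulated dg category over $\mathbb Q$ is equivalent to $\mathcal W(L)$ for an orthant skeleton $L$ if and only if it is homotopically finitely presented and has decomposable diagonal (§2.1).

**Corollary D.** The following schemes have orthant mirrors:

* every $X$ as in Theorem A such that $X_{\rm red}$ is stratified by open subsets of affine spaces;
* $Y\times\mathbb A^1$, for every separated $Y$ of finite type over $\mathbb Q$.

The first class contains split toric varieties (normal or not), schemes defined by monomial ideals, split flag and Schubert varieties, $\overline M_{0,n}$, and all open subschemes of these. Condition (2) of Theorem B holds whenever $X$ is stratified by invariant open subsets of representations of $T$. This includes the varieties of [KK].

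The equivalences extend by scalars to every field of characteristic zero. The skeleta are not canonical, and their dimension exceeds $\dim X$. For normal toric varieties, the skeleton of [FLTZ] is smaller. I make no claim in positive characteristic.

### Method and credit

Section 3 presents $\operatorname{Coh}X$ as a quotient of a category with a full exceptional collection. The existence of such a presentation is due to Efimov [E1, E2]. We reprove the part we need in order to add equivariance and a bound on the number of blocks.

The main new step, in §4, converts an arbitrary such presentation into one by a poset with purely combinatorial relations. Section 5 realizes each relation as the vanishing of a microstalk. This reverses the method of [GPS1], which presents a given Fukaya category as a quotient of a poset category.

## 2. Preliminaries

### 2.1. Categories

Fix $M=\mathbb Z^r$. Theorems A and C use only $M=0$.

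A *category* is a small idempotent-complete pretriangulated dg category with an action of $M$. Equivalently, it is the category of perfect modules over a dg category whose Hom complexes carry an extra $M$-grading. Functors, transformations and bimodules are equivariant and derived. Universal properties are meant ∞-categorically. Generation allows cones, summands and $M$-translates.

Let $\Delta_C$ be the diagonal bimodule of $C$. The category $C$ is *smooth* if $\Delta_C$ is perfect. A functor $g$ gives an adjunction $g_!\dashv g^*$ on bimodules. A *free* bimodule is one freely generated by a single morphism between two given objects.

If $C$ is smooth and $\alpha,\beta:C\to D$ are functors, inducing $\Delta_C$ along $(\alpha,\beta)$ gives a perfect $D$-bimodule $B_{\alpha,\beta}$. For every $g:D\to D'$,
$$\operatorname{Map}(B_{\alpha,\beta},\,g^*\Delta_{D'})=\operatorname{Nat}(g\alpha,g\beta).\tag{1}$$

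A smooth category has *decomposable diagonal* if $[\Delta_C]$ is an integer combination of classes of free bimodules. By Thomason's theorem on dense subcategories [Th], $\Delta_C$ is then an iterated cone of shifted free bimodules, without taking summands.

A *finite quotient* $q:A\to D$ is the idempotent-completed quotient by the subcategory generated by one object. We use these standard facts [Ne; E1, §3].

* **(Q1)** The essential image of $q$ is closed under cones and contains $E\oplus E[1]$ for every $E\in D$. Hence a composite of finite quotients is a finite quotient.
* **(Q2)** Every morphism $q(x)\to q(y)$ is isomorphic, over $q(y)$, to the image of a morphism $x'\to y$.
* **(Q3)** The functor $q_!$ on perfect bimodules also has properties (Q1) and (Q2), and $q_!\Delta_A\simeq\Delta_D$.

A category is *directed with $b$ blocks* if it is generated by finitely many objects $x_i$, each assigned a level in $\{1,\dots,b\}$, with the following property. The space $\bigoplus_{\chi\in M}\operatorname{Ext}^*(x_i,\chi\cdot x_j)$ is finite-dimensional, equals $\mathbb Q\cdot\mathrm{id}$ if $i=j$, and vanishes for $i\ne j$ unless $x_i$ has lower level than $x_j$.

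Over a directed category, a module or bimodule is perfect exactly when its total cohomology on the generators is finite-dimensional. The bar resolution and (Q3) show that directed categories and their quotients have decomposable diagonal.

We write $b(C)\le b$ if $C$ is a finite quotient of a directed category with $b$ blocks.

### 2.2. Sheaves and Fukaya categories

Let $\operatorname{Sh}_L(N)$ be the unbounded derived category of sheaves with microsupport in $L$. Let $L^a$ be the fibrewise negative of $L$.

By [GPS1, Theorem 1.1 and the remark following it], $\operatorname{Perf}\mathcal W(T^*N,\partial_\infty L^a)$ is canonically the category of compact objects in $\operatorname{Sh}_{L\cup0_N}(N)$. Cotangent fibres away from the stop corepresent stalks. Killing the fibres outside the support gives
$$\mathcal W(L^a)\simeq\operatorname{Sh}_L(N)^c.\tag{2}$$

Suppose now that $L\subset T^*\mathbb R^m=\mathbb C^m$ is also invariant under radial scaling, and that $x\cdot y=0$ on $L$. Then
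$$\mathcal W(L)\simeq\operatorname{Perf}\mathcal W(\mathbb C^m,L\cap S^{2m-1}).\tag{3}$$
Indeed, [GPS1, Theorem 1.4] identifies the opposite of the right side with compact microsheaves on the relative core $L$. These are computed from $L\times0$ in the contactization of $\frac12(y\,dx-x\,dy)$. The substitution $t\mapsto t+\frac12x\cdot y$ identifies this contactization with that of $y\,dx$, and it fixes $L\times0$. So these microsheaves form the category $\operatorname{Sh}_L(\mathbb R^m)$.

In particular, for unions of coordinate orthants, $\mathcal W(L)\simeq\mathcal W(iL)$. On sheaves this is the Fourier–Sato transform.

## 3. From varieties to directed categories

Given a bimodule map $f:B\to\Delta_D$, let $D\langle f\rangle$ denote the category with the following universal property. A functor $D\langle f\rangle\to D'$ is a functor $g:D\to D'$ together with a nullhomotopy of
$$B\to\Delta_D\to g^*\Delta_{D'}.$$
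Attaching along the zero map from $B[-1]$ freely adjoins a map $B\to g^*\Delta_{D'}$.

Given a finite quotient $q:A\to D$, call a $D$-bimodule *liftable* if it is induced from a perfect $A$-bimodule.

**Lemma 3.1.** Suppose $A$ is directed with $b$ blocks and $B$ is liftable. Then $D\langle f\rangle$ is a finite quotient of a directed category $A'$ with $2b$ blocks, and $A\to D\langle f\rangle$ factors through $A'$.

*Proof.* By (Q2) and (Q3), lift $f$ to a map $\tilde B\to\Delta_A$ of perfect bimodules. Let $\Theta$ be its cone. Let $A'$ be the upper triangular gluing of two copies of $A$ along $\Theta$. It is directed with $2b$ blocks.

A functor out of $A'$ consists of two functors $g_0,g_1$ out of $A$ and a bimodule map $\Theta\to\hom(g_0-,g_1-)$. Restricting along $\Delta_A\to\Theta$ gives a transformation $g_0\to g_1$. Take the finite quotient that inverts this transformation on the generators.

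The result classifies functors $g$ together with an extension of $\Delta_A\to g^*\Delta$ to $\Theta$, that is, a nullhomotopy on $\tilde B$. Killing a generator of $\ker q$ now gives $D\langle f\rangle$. ∎

Apart from the count and the equivariance, the next result is Efimov's [E2]. The proof uses Mather's mapping torus trick [Ma].

**Proposition 3.2.** Suppose $C$ has decomposable diagonal and is a retract of a category $D$ with $b(D)\le b$. Then $b(C)\le4b$.

*Proof.* Choose $\iota:C\to D$ and $\rho:D\to C$ with $\rho\iota\simeq\mathrm{id}$. Choose a finite quotient $q:A\to D$ with $A$ directed with $b$ blocks.

Write $\Delta_C$ as an iterated cone of shifted free bimodules on objects $c_1,\dots,c_k$. Add $k$ completely orthogonal exceptional objects to both $A$ and $D$, and let $\rho$ send them to the $c_i$. This does not increase $b$. We may therefore assume $c_i=\rho q(a_i)$.

Put $\pi=\iota\rho$ and $B=B_{\mathrm{id},\pi}$. The bimodule $B\oplus B[1]$ is liftable by (Q3). Freely adjoin a map from it. Then take the finite quotient inverting the transformation $g\to g\pi$ given by (1). By Lemma 3.1 the resulting category $D_1$ has $b(D_1)\le2b$. It classifies triples
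$$(g,\quad\theta:g\xrightarrow{\sim}g\pi,\quad\eta:B[1]\to g^*\Delta).$$

Consider quadruples consisting of a functor $g$ on $D$, a functor $g'$ on $C$, and equivalences $g'\simeq g\iota$ and $g\simeq g'\rho$. Eliminating $g'$ identifies them with pairs $(g,\theta)$. Eliminating $g$ identifies them with pairs $(g',t)$, where $t$ is an automorphism of $g'$. So $D_1$ also classifies triples $(g',t,\eta)$.

For the universal triple, $\eta$ and $t-1$ define a map
$$f:\ g_!B[1]\oplus g'_!\Delta_C\longrightarrow\Delta_{D_1}.$$
Its source is liftable, for two reasons.

* The equivalence $\theta$ gives $g_!B\simeq g_!\Delta_D\simeq(gq)_!\Delta_A$.
* The bimodule $g'_!\Delta_C$ is an iterated cone of free bimodules on the objects $g'(c_i)\simeq gq(a_i)$.

Hence $b(D_1\langle f\rangle)\le4b$. The space of maps $\eta$ with a nullhomotopy is contractible. So is the space of automorphisms $t$ with a homotopy to $1$. Thus $D_1\langle f\rangle$ classifies just $g'$, and is equivalent to $C$. ∎

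**Proposition 3.3.** For $X$ as in Theorem B, $\operatorname{Coh}^TX$ is a retract of a category $D$ with $b(D)\le4(2d+1)$.

*Proof.* Suppose first that $X$ is projective, and put $C=\operatorname{Coh}^TX$. Choose a linearized ample bundle $\mathcal O(1)$. By Serre's theorem there is an equivariant exact sequence
$$0\to Z\to F_{2d}\to\cdots\to F_0\to\mathcal O_\Delta\to0,\qquad F_i=V_i\boxtimes\mathcal O(-a_i),$$
with $V_i$ vector bundles and $a_0<a_1<\cdots$. Since $\operatorname{Ext}^{2d+1}(\mathcal O_\Delta,Z)=0$, the sheaf $\mathcal O_\Delta$ is a direct summand of $F_\bullet$ in the derived category.

Let $A$ be the directed category on $x_{2d},\dots,x_0$ with $\hom(x_i,x_j)=H^0(\mathcal O(a_i-a_j))$ for $i>j$. It has $2d+1$ blocks. Define $\phi:A\to C$ by $x_i\mapsto\mathcal O(-a_i)$.

By the Künneth formula, the differentials of $F_\bullet$ lie in $\operatorname{Hom}(V_i,V_{i-1})\otimes\hom(x_i,x_{i-1})$. They therefore define a functor $\psi:C\to A$,
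$$\psi(G)=\big[R\Gamma(G\otimes V_{2d})\otimes x_{2d}\to\cdots\to R\Gamma(G\otimes V_0)\otimes x_0\big].$$
The composite $\phi\psi$ is the integral transform with kernel $F_\bullet$. So it has an idempotent endomorphism $\epsilon$ with image $\mathrm{id}_C$.

Apply Lemma 3.1 twice, using $B_{\psi,\psi}$. First adjoin an endomorphism $e$ of $\psi$, and then a nullhomotopy of $e^2-e$. The result $D$ has $b(D)\le4(2d+1)$.

The pair $(\phi,\epsilon)$, with a nullhomotopy of $\epsilon^2-\epsilon$, defines $\rho:D\to C$. Idempotents split in the homotopy category of $\operatorname{Fun}(C,D)$. Let $\iota$ be the image of $e$. Then $\rho\iota$ is the image of $\epsilon$, which is $\mathrm{id}_C$.

In general, embed $X$ equivariantly as an open subset of a smooth projective $\bar X$, using [Su] and equivariant resolution. Restriction to $X$ is a finite quotient [Ne]. Its kernel is generated by the tensor product $E$ of $\bigoplus_i\mathcal O(-a_i)$ with the Koszul complex of eigensections cutting out $\bar X\setminus X$. The retraction for $\bar X$ descends, and exhibits $\operatorname{Coh}^TX$ as a retract of $D/\iota(E)$. ∎

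## 4. From directed categories to posets

An *$M$-poset* is a poset with a free $M$-action and finitely many orbits, in which each element is comparable to only finitely many others. Its *height* is the largest $h$ for which there is a chain $p_0<\dots<p_h$.

Let $[P]$ be the bounded derived category of presheaves of vector spaces on $P$ of finite total dimension. We identify each $p\in P$ with its representable presheaf. The following facts are standard.

* The category $[P]$ is directed, and $\operatorname{Ind}[P]=\operatorname{Fun}(P^{op},D(\mathbb Q))$.
* Functors $[P]\to C$ are equivariant diagrams $P\to C$.
* Every presheaf has projective dimension at most the height of $P$.

For a finite down-closed subset $I\subset P$, put $\mathbb Q_I=\operatorname{colim}_{p\in I}p$. Then $\hom(\mathbb Q_I,F)=\lim_{I^{op}}F$.

Let $\operatorname{sd}P$ be the poset of nonempty chains in $P$, ordered by inclusion. The maps
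$$\max:\operatorname{sd}P\to P,\qquad\min:\operatorname{sd}P\to P^{op}$$
are ∞-categorical localizations at the arrows they send to identities. Indeed, the fibre of $\max$ over $p$ has a least element. It is cofinal in $\{c:\max c\le p\}$, because $c\mapsto c\cup\{p\}$ is left adjoint to its inclusion. So left Kan extension is inverse to pullback on diagrams inverting those arrows. In particular, pullback along either map does not change the limit or colimit of a diagram.

The first lemma replaces complexes of any amplitude by ordinary presheaves, at a fixed cost in height.

**Lemma 4.1.** Let $P$ have height at most $h$, and let $E_1,\dots,E_s\in[P]$. There are an $M$-poset $Q$ of height at most $h+2$, a finite quotient $\operatorname{tot}:[Q]\to[P]$, and presheaves $V_0,\dots,V_s\in[Q]$ concentrated in degree zero, such that $V_0$ generates the kernel and $\operatorname{tot}V_j\simeq E_j$ for $j\ge1$.

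*Proof.* Represent the $E_j$ by complexes in homological degrees $|i|<n$. Let $S$ be the poset with elements $z_i,a_i,b_i,w_i$ for $|i|\le n$, and relations
$$z_i<a_i<w_i,\qquad z_i<b_i<w_i,\qquad z_{i+1}<w_i .$$
It has height $2$. Put $Q=P\times S$.

Consider $S$-diagrams in which $a_i$ and $b_i$ are zero, each square is a pushout, and each $z_{i+1}\to w_i$ is invertible. Such a diagram is the same as its value at $z_0$. Imposing these relations therefore gives a finite quotient $\operatorname{tot}:[Q]\to[P]$.

Its kernel is generated by the external products of the objects $p\in P$ with $a_i$, with $b_i$, and with the cokernels of the injections $a_i\sqcup_{z_i}b_i\to w_i$ and $z_{i+1}\to w_i$. Let $V_0$ be their direct sum, with $p$ running over orbit representatives.

We have $\operatorname{tot}V=V\otimes_SU$, where $U$ is the diagram satisfying the relations with $U(z_0)=\mathbb Q$. A free model of $U$ has generators $\zeta_i,\alpha_i,\beta_i$, and $\omega_i$ for $i<n$. They sit at $z_i,a_i,b_i,w_i$ in degrees $i,i+1,i+1,i+2$, with
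$$d\alpha_i=d\beta_i=\zeta_i,\qquad d\omega_i=\zeta_{i+1}-\alpha_i+\beta_i .$$

Let $G_\bullet$ be the complex representing $E_j$, with cycles $Z_i$. Define $V=V_j$ by
$$V(z_i)=Z_i,\quad V(a_i)=G_{i+1},\quad V(b_i)=0,\quad V(w_i)=Z_{i+1}.$$
The structure maps are the inclusion $Z_{i+1}\to G_{i+1}$, the differential $G_{i+1}\to Z_i$, and the identity $V(w_i)\to V(z_{i+1})$. Then
$$\operatorname{tot}V=\bigoplus_i\big(Z_i\zeta_i\oplus G_{i+1}\alpha_i\oplus Z_{i+1}\omega_i\big).$$
The map $z\zeta_i\mapsto z$, $x\alpha_i\mapsto x$, $z\omega_i\mapsto0$ is a surjective chain map to $G_\bullet$. Its kernel is spanned by the $z\omega_i$ and their differentials $z\zeta_{i+1}-z\alpha_i$, so it is acyclic. ∎

The second lemma replaces a presheaf by a diagram of rational Moore spaces. Rational coefficients are essential to its proof.

**Lemma 4.2.** Let $V$ be a presheaf of finite-dimensional $\mathbb Q$-vector spaces on a finite poset $Q$ of height at most $k$. There is a finite simplicial complex $Y$ of dimension at most $k+2$, with a base vertex $*$ and a label $\ell(\sigma)\in Q$ on every other simplex, such that:

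* $\ell(\tau)\ge\ell(\sigma)$ whenever $\tau\subset\sigma$;
* the subcomplex $Y_q=\{*\}\cup\{\sigma:\ell(\sigma)\ge q\}$ has reduced rational homology $V(q)$, concentrated in degree $2$, naturally in $q$.

*Proof.* Choose $n\ge2$ bounding all $\dim V(q)$. For a vector space $H$ of dimension at most $n$, let $\mathrm BH$ be the classifying space of its discrete additive group. Its rational homology is $\Lambda^*H$, and doubling acts on $\Lambda^iH$ by $2^i$.

Adding maps in the suspension coordinate gives self-maps
$$f_j=(\text{doubling})-2^j\cdot\mathrm{id}$$
of $S^1\wedge\mathrm BH$ that are strictly natural in $H$. The composite $f_2\cdots f_n$ kills $\Lambda^iH$ for $i\ge2$ and is invertible on $\Lambda^1H$. Its reduced mapping telescope is thus a simply connected pointed space, functorial in $H$, with reduced rational homology $H$ in degree $2$. Let $\mathbb M_q$ be this space for $H=V(q)$.

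We construct labelled complexes $Y^j$ of dimension at most $j$ and natural maps $Y^j_q\to\mathbb M_q$. Each $Y_q^j$ will be simply connected. The relative homology $H_*(\mathbb M_q,Y_q^j;\mathbb Q)$ will be concentrated in degree $j+1$, where it forms the $(j-1)$st syzygy of $V$. Start with $Y^1=*$.

Given $Y^j$, take a projective cover of this syzygy, with generators at elements $q_\nu$. By the rational relative Hurewicz theorem, a nonzero multiple of each generator is represented by a map
$$(D^{j+1},S^j)\to(\mathbb M_{q_\nu},Y^j_{q_\nu}).$$
Make its boundary simplicial, and attach the simplicial mapping cone [Ha, §2.C]. Give the new simplices the label $q_\nu$. They map to $\mathbb M_{q_\nu}$, and hence to $\mathbb M_q$ for every $q\le q_\nu$. This defines $Y^{j+1}$.

The exact sequence of the triple identifies the new relative homology with the kernel of the projective cover. The $(k+1)$st syzygy vanishes, so $Y=Y^{k+2}$ works. ∎

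**Lemma 4.3.** Let $P$ have height at most $h$, and let $E_1,\dots,E_s\in[P]$. There are an $M$-poset $P'$ of height at most $h+5$, a finite quotient $u:[P']\to[P]$, and nonempty finite down-closed subsets $I_0,\dots,I_s\subset P'$ of height at most $h+4$, such that:

* $\ker u$ is generated by $\mathbb Q_{I_0}$ and the cones of an invariant set $W$ of arrows of $P'$;
* $u(\mathbb Q_{I_j})\simeq E_j[2]$ for $j\ge1$.

*Proof.* Take $Q$ and the $V_j$ from Lemma 4.1. Choose a finite down-closed $Q_0\subset Q$ containing their supports. Form $Q^+$ by adjoining an element $\infty$ above $Q_0$, together with its $M$-translates. Since a zero object is terminal, $[Q^+]/\infty\simeq[Q]$.

Apply Lemma 4.2 to each $V_j|_{Q_0}$. Let $R_j$ be the poset of simplices of the resulting complex $Y$, ordered by reverse inclusion. It has height at most $h+4$. The labels, with $\ell(*)=\infty$, give an order-preserving map $\ell_j:R_j\to Q^+$.

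The value of $\operatorname{colim}\ell_j\in[Q^+]$ at $q$ is the chain complex of the nerve of $\{\ell_j\ge q\}$. This is $C_*(Y_q)$ for $q\le\infty$, with $Y_\infty=*$, and zero elsewhere. Hence
$$\operatorname{cone}(\infty\to\operatorname{colim}\ell_j)\simeq V_j[2].$$
Add to $R_0$ an isolated element mapping to $\infty$. Then $[Q^+]/\operatorname{colim}\ell_0\simeq[P]$, and $\operatorname{colim}\ell_j$ maps to $E_j[2]$ for $j\ge1$.

It remains to turn the maps $\ell_j$ into inclusions. Put $R=M\times\coprod_jR_j$, with its equivariant map $\ell:R\to Q^+$. Form the mapping cylinder
$$P'=\operatorname{sd}Q^+\ \sqcup\ (\operatorname{sd}R\times\{0<1\}),$$
with the extra relations $\tau<(\sigma,1)$ for $\tau\subset\ell(\sigma)$. The function $\tau\mapsto|\tau|-1$, $(\sigma,\varepsilon)\mapsto|\sigma|-1+\varepsilon$ is strictly increasing. So $P'$ has height at most $h+5$.

Define self-maps $\lambda,\kappa$ of $P'$ that fix $\operatorname{sd}Q^+$, by $\lambda(\sigma,\varepsilon)=\ell(\sigma)$ and $\kappa(\sigma,\varepsilon)=(\sigma,1)$. Then $\mathrm{id}\le\kappa\ge\lambda$, through arrows that $\lambda$ sends to identities. Thus the retraction $\lambda:P'\to\operatorname{sd}Q^+$ is a localization.

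Consequently $\max\circ\lambda:P'\to Q^+$ is the localization at the set $W$ of arrows it sends to identities. The subsets $I_j=\operatorname{sd}R_j\times\{0\}$ are down-closed, and $\mathbb Q_{I_j}$ maps to $\operatorname{colim}\ell_j$. Take $u$ to be the composite $[P']\to[Q^+]\to[P]$. ∎

**Proposition 4.4.** If $b(C)\le b$, then $C$ is a finite quotient of $[P]$ for an $M$-poset $P$ of height at most $5(b-1)$.

*Proof.* By (Q1) we may assume that $C$ is directed with $b$ blocks. For $b=1$, take $P$ discrete.

For $b>1$, let $C_-$ be generated by the first $b-1$ blocks, and let $y_1,\dots,y_s$ be the last block. The module $\hom(-,y_j)$ on $C_-$ is represented by an object $G_j\in C_-$. A functor out of $C$ is then a functor $g$ out of $C_-$ together with one morphism out of each $g(G_j)$.

By induction there is a finite quotient $[P]\to C_-$, with $P$ of height at most $h=5(b-2)$. It is essentially surjective, because restriction of modules is fully faithful and preserves finite-dimensionality. Choose $E_j\in[P]$ mapping to $G_j[-2]$, and apply Lemma 4.3.

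Form $P''$ by adjoining to $P'$ an element $e_j$ above $I_j$ for each $j\ge1$, together with its translates. The height remains at most $h+5$. A diagram on $P''$ is a diagram $g$ on $P'$ with one morphism out of each $g(\mathbb Q_{I_j})$. Killing the kernel of $[P']\to C_-$ inside $[P'']$ therefore gives $C$. ∎

## 5. From posets to skeleta

Let $\Sigma$ be a finite simplicial fan, or a closed locally finite simplicial complex, in a Euclidean space. Let $K$ be its poset of open cells, indexed by their vertex sets. For a fan, the origin is indexed by $\emptyset$. Let $L_\Sigma$ be the union of the conormal bundles of the cells.

A covector $\xi$ conormal to $\sigma$ at $x$ has a sign on each vertex $v$ of the link of $\sigma$. This is the sign of $\xi(y-x)$ for $y$ in the cell $\sigma\cup v$. Call $\xi$ *generic of type $(\sigma,J)$* if it is negative on the link vertices in $J$ and positive on all the others.

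**Lemma 5.1.** Taking stalks gives $\operatorname{Sh}_{L_\Sigma}\simeq\operatorname{Fun}(K,D(\mathbb Q))$. Let $\Omega\subset L_\Sigma$ be a nonempty open conic set of generic covectors of type $(\sigma,J)$. The microsupport of $F\in\operatorname{Sh}_{L_\Sigma}$ misses $\Omega$ if and only if
$$F(\sigma)\longrightarrow\lim_{\emptyset\ne\tau\subset J,\ \sigma\cup\tau\in K}F(\sigma\cup\tau)\quad\text{is an isomorphism.}\tag{4}$$

*Proof.* The cells and their complement form a Whitney stratification. So $\operatorname{Sh}_{L_\Sigma}$ consists of the sheaves supported on $|\Sigma|$ that are locally constant on cells. These are the diagrams on $K$, with $F(\sigma)$ equal to the sections on the open star [KS, Chapter VIII; GPS1, §4].

Near a generic covector, $L_\Sigma$ is the conormal bundle of $\sigma$. Such a covector lies in the microsupport exactly when its microstalk is nonzero [KS, §7.5; GPS1, §4]. The microstalk is the fibre of
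$$F(\sigma)\to\Gamma\big(\operatorname{star}(\sigma)\cap\{\xi<\xi(x)\},F\big).$$

Cover this open set by its intersections with the stars of $\sigma\cup v$, for $v\in J$. The multiple intersection indexed by $\tau\subset J$ is empty if $\sigma\cup\tau\notin K$. Otherwise it contracts linearly to a point of the cell $\sigma\cup\tau$, preserving cells until the final moment, so its sections are $F(\sigma\cup\tau)$. Čech descent gives (4). ∎

For $J=\emptyset$, condition (4) says that $F(\sigma)=0$. For $J=\{v\}$, it says that $F(\sigma)\to F(\sigma\cup v)$ is invertible.

**Proposition 5.2.** Suppose $b(C)\le b$.

(a) If $M=0$, then $C\simeq\mathcal W(L)$ for an orthant skeleton $L$.

(b) For $m=10b+2$ there is a compactly supported polyhedral skeleton $L\subset T^*(\mathbb T^r\times\mathbb R^m)$ with an $M$-equivariant equivalence $C\simeq\mathcal W(\tilde L)$. Finitely many prescribed finite quotients of $C$ can be realized at the same time by subskeleta of $L$.

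*Proof.* By Proposition 4.4, $C=[P]/E_1$ with $P$ of height at most $5(b-1)$. Lift generators of the kernels of the prescribed quotients to $E_2,\dots,E_s\in[P]$, using (Q1). Lemma 4.3 gives $P'$ of height at most $n=5b$, with
$$\operatorname{Ind}C=\{F\in\operatorname{Fun}(P'^{op},D(\mathbb Q)) : F\text{ inverts }W,\ \lim\nolimits_{I_j^{op}}F=0\text{ for }j=0,1\}.\tag{5}$$

**(a)** Let $K$ be the order complex of $P'$, including the empty face. Let $\Sigma\subset\mathbb R^{P'}$ be the fan of coordinate cones indexed by $K$. Then $iL_\Sigma=L_K$. For $\sigma\in K$ and a set $J$ of vertices of its link, consider the open orthant
$$O(\sigma,J)=\{x_v>0\ (v\in\sigma),\ \ \xi_v<0\ (v\in J),\ \ \xi_v>0\ (v\notin\sigma\cup J)\}\cap L_\Sigma .$$
It consists of generic covectors of type $(\sigma,J)$.

Pull back along $\min:\operatorname{sd}P'\to P'^{op}$, and extend by $F(\emptyset)=0$. This identifies the presheaves inverting $W$ with the diagrams on $K$ that vanish at $\emptyset$ and invert a certain set $W'$ of arrows $\sigma\to\sigma\cup v$. Indeed, an arrow collapsed by $\min$ is a composite of collapsed arrows of this form. An arrow $p<p'$ in $W$ is represented by $\{p'\}\to\{p,p'\}$.

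Delete from $L_\Sigma$ the orthants
$$O(\emptyset,\emptyset),\qquad O(\emptyset,I_0),\qquad O(\emptyset,I_1),\qquad O(\sigma,\{v\})\ \text{ for }(\sigma\to\sigma\cup v)\in W'.$$
Call the result $L'$. By Lemma 5.1 these deletions impose exactly the conditions in (5). Thus $\operatorname{Sh}_{L'}\simeq\operatorname{Ind}C$. By (2) and (3), the orthant skeleton $L=i(L')^a$ has $\mathcal W(L)\simeq C$.

**(b)** Form $P''$ by adjoining to $P'$ an element $e_j$ above $I_j$ for each $0\le j\le s$, together with its translates. Its height is at most $n$. Presheaves on $P'$ are the same as presheaves on $P''$ vanishing at the new elements.

Let $K$ be the order complex of $\operatorname{sd}P''$, so $\dim K\le n$. Its poset of nonempty faces maps to $P''^{op}$ by the localization $\min\circ\max$. The link of the vertex $e_j$ has face poset $\operatorname{sd}^2I_j$. As in (a), it follows that (5) is cut out of the diagrams on $K$ by conditions (4) of the following types, and their translates:

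1. $(\sigma,\{v\})$, for a certain set of arrows $\sigma\to\sigma\cup v$ with $\sigma\neq\emptyset$;
2. $(e_j,\emptyset)$, for all $j$;
3. $(e_j,\text{all link vertices})$, for $j=0,1$.

Imposing type 3 for a further index $j$ kills $E_j$. It remains to embed $K$ so that all these types occur.

*Two simplices of $K$ with the same set of vertex orbits are translates.* To see this, suppose $c_0\subset\dots\subset c_k$ and $c_0+\chi_0\subset\dots\subset c_k+\chi_k$ are both flags of chains. The chain $c_k+\chi_k$ contains both $c_i+\chi_i$ and $c_i+\chi_k$. A chain meets each orbit at most once, since $P''$ has finite height. So $\chi_i=\chi_k$. Note also that the vertices of a single simplex lie in distinct orbits.

Choose points $a_v\in\mathbb R^r$ equivariantly in the vertex $v$. Choose real numbers $t_v$ with $t_v=t_w$ exactly when $v$ and $w$ lie in the same orbit. Map $K$ to $\mathbb R^r\times\mathbb R^m$, linearly on simplices, by
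$$v\mapsto(a_v;\ t_v,t_v^2,\dots,t_v^m),\qquad m=2n+2 .$$

Any $m+1$ points of the moment curve are affinely independent. Hence two points of $|K|$ with the same second coordinate have the same barycentric coordinates on vertex orbits. They are therefore translates, and the first coordinate distinguishes translates. So the map is an equivariant closed embedding. Let $\Sigma$ be its image.

A polynomial in $t$ of degree at most $m$ defines an affine function on $\mathbb R^m$. For small $\varepsilon>0$, the polynomial
$$\big((t-t_v)^2-\varepsilon\big)\prod_{w\in\sigma}(t-t_w)^2$$
has degree at most $2n+2$. It vanishes on $\sigma$, is negative on the orbit of $v$, and is positive on all remaining orbits. By the italicized statement, $v$ is the only vertex of its orbit in the link of $\sigma$. So its differential is generic of type $(\sigma,\{v\})$. The polynomials $\pm(t-t_{e_j})^2$ give types 2 and 3.

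Delete from $L_\Sigma$ all generic covectors of the listed types, and apply the fibrewise negation. The result $\tilde L$ is $M$-invariant, so it descends to a compactly supported skeleton $L$. Lemma 5.1 and (2) give $\mathcal W(\tilde L)\simeq C$. The additional deletions of type 3 give the required subskeleta. ∎

## 6. Proofs of the main results

**Proof of Theorem C.** By Lemma 5.1, (2) and (3), the category of an orthant skeleton is a finite quotient of $[K^{op}]$. It therefore has decomposable diagonal, and it is homotopically finitely presented by [E1, §2].

Conversely, a homotopically finitely presented category is, by definition, a retract of
$$D=\operatorname{Perf}\mathbb Q\langle x_1,\dots,x_k\rangle,\qquad dx_i\in\mathbb Q\langle x_1,\dots,x_{i-1}\rangle .$$
Adjoining $x_i$ is an attachment along a shifted free bimodule on the generating object. So $b(D)\le2^k$ by Lemma 3.1. Now apply Propositions 3.2 and 5.2(a). ∎

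**Proof of Theorem A.** Efimov [E1] proved that $\operatorname{Coh}X$ is homotopically finitely presented for every separated scheme of finite type in characteristic zero.

External product and Grothendieck duality identify perfect $\operatorname{Coh}X$-bimodules with $\operatorname{Coh}(X\times X)$. Free bimodules correspond to external products, and the diagonal bimodule corresponds to $\Delta_*\omega_X$ [Lu, proof of Theorem 6.3]. So condition (2) says exactly that $\operatorname{Coh}X$ has decomposable diagonal. Theorem C gives the equivalence of (1) and (2).

Now let $Y$ be a Weinstein sector. Under the Künneth embedding, the diagonal bimodule of $\mathcal W(Y)$ is represented by a pushoff of the geometric diagonal [GPS2, Theorem 1.5, Proposition 1.6]. Products of cocores and linking disks generate $\mathcal W(Y^-\times Y)$ under cones, without summands [GPS2, Theorem 1.14]. Hence $\operatorname{Perf}\mathcal W(Y)$ has decomposable diagonal. This proves the last assertion. ∎

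**Proof of Theorem B.** Let $M$ be the character lattice of $T$. Perfect bimodules over $\operatorname{Coh}^TX$ form the category $\operatorname{Coh}^T(X\times X)$, and the diagonal bimodule is $\mathcal O_\Delta$ [BFN]. So condition (2) again means that the diagonal is decomposable.

Assume (2). Propositions 3.3 and 3.2 give $b(\operatorname{Coh}^TX)\le16(2d+1)$. Proposition 5.2(b) then gives (1), with
$$m=10\cdot16(2d+1)+2=320d+162 .$$
Restriction to an invariant open set is a finite quotient, as in the proof of Proposition 3.3. This gives the subskeleta $L_i$.

Assume (1). Choose a Whitney triangulation whose conormals contain $L$ and in which the support is a finite subcomplex. Let $P$ be the opposite face poset of the lift of this subcomplex. Then $\mathcal W(\tilde L)$ is the quotient of $[P]$ by corepresentatives of microstalks [GPS1, §4]. So its diagonal is decomposable, which is (2).

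Finally, pass to $M$-equivariant objects in the ind-completions. On one side we obtain sheaves on $\mathbb T^r\times\mathbb R^m$ with microsupport in $L^a$. On the other we obtain $\mathcal O(T)$-modules in $\operatorname{QCoh}^TX$, which form $\operatorname{QCoh}X$. Taking compact objects gives $\mathcal W(L)\simeq\operatorname{Coh}X$, compatibly with the restrictions to the $U_i$. ∎

**The lower bound.** Let $L\subset T^*N$ be a compactly supported skeleton. A triangulation as above presents $\mathcal W(L)$ as a quotient of $[P]$, with $P$ finite of height at most $\dim N$. So $\mathcal W(L)$ has Rouquier dimension at most $\dim N$ (compare [FH]). The Rouquier dimension of $\operatorname{Coh}X$ is at least $d$ [Ro]. Any such mirror of $X$ therefore has $\dim N\ge d$.

**Proof of Corollary D.** Consider the property that $G_0(X)\otimes G_0(Z)\to G_0(X\times Z)$ is surjective for every $Z$ of finite type. It holds for affine space by homotopy invariance, and it depends only on $X_{\rm red}$. By the right exact localization sequence, it passes to open subsets. For the same reason it holds for $X$ if it holds for a closed subset and its complement. The same argument works for $G_0^T$, starting from representations of $T$.

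For $Y\times\mathbb A^1$, the diagonal class is zero, because the diagonal of $\mathbb A^1$ is a principal divisor. ∎

For a smooth projective $X$, condition (2) of Theorem A forces $h^{p,q}(X)=0$ for $p\ne q$, by taking Chern characters. So, for example, curves of positive genus and K3 surfaces have no mirror of this kind, although their products with $\mathbb A^1$ do.
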